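\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\hK}{\widehat K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Emp}{Emp}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Entropy functions of minimal diffeomorphisms]{Invariant measures and entropy functions of minimal smooth diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which simplices of invariant measures, together with which entropy functions, occur for $C^\infty$ diffeomorphisms of closed manifolds. Upper semi-continuity of the entropy is necessary by a theorem of Newhouse, and we show that it is the only restriction. Given a metrizable Choquet simplex $S$ and a nonnegative upper semi-continuous affine function $h$ on $S$, we construct a minimal $C^\infty$ diffeomorphism of a fixed closed $6$-manifold whose set of all invariant measures is $S$ and whose entropy function is $h$. Moreover, every ergodic measure of this diffeomorphism is pseudo-physical.
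\end{abstract}
\maketitle

\section{Introduction}

The invariant measures of a homeomorphism of a compact metric space form a Choquet simplex, on which the entropy is an affine function. Downarowicz \cite{D} proved that every simplex arises from a minimal subshift. Downarowicz and Serafin \cite{DS} then proved that every nonnegative upper semi-continuous affine function on it can be prescribed as the entropy function. For $C^\infty$ diffeomorphisms the entropy is again upper semi-continuous \cite{N}, but much less is known in the converse direction. Windsor \cite{Wi} built minimal diffeomorphisms with a prescribed number of ergodic measures, and Herman \cite{H} built one with positive entropy. On surfaces, Katok \cite{K} showed that positive entropy forces horseshoes, a restriction which disappears for homeomorphisms \cite{BCL}.

The closest result to ours is due to Lin and Tian \cite{LT}. They realize every pair of Downarowicz and Serafin on an isolated minimal Cantor \emph{subsystem} of a $C^\infty$ diffeomorphism, on any closed manifold of dimension at least three. We realize the pair by the diffeomorphism itself, with no further invariant measures, and we make the diffeomorphism minimal on the whole manifold.

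Our method for making the ergodic measures pseudo-physical (Section \ref{s5}) comes from the study of typical continuous interval maps by Catsigeras and Troubetzkoy \cite{CT}. They approximate an ergodic measure by a periodic orbit and perturb the map so that an interval shrinks onto that orbit. This fixes the statistics of many points in a robust way, and Baire's theorem does the rest. They also produce entropy with a nested cascade of horseshoes, which resembles the cascade of Section \ref{s3}. A minimal map has no trapping region, so here sets will shrink only temporarily.

\subsection{Definitions}
Smooth means $C^\infty$, and $\T=\R/\Z$. On a closed manifold, $\Leb$ is a normalized Riemannian volume. The probability measures on a compact metric space $X$ form a space $\mathcal P(X)$, with the weak$^*$ distance
$$\dist(\mu,\nu)=\sum_{i\ge1}2^{-i}\Big|\int\Psi_i\,d\mu-\int\Psi_i\,d\nu\Big|,$$
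where $(\Psi_i)$ is dense among the continuous maps $X\to[0,1]$. We write $\M_f$ for the set of invariant probability measures of $f$. We put $\Emp_n(f,y)=\frac1n\sum_{j<n}\delta_{f^jy}$, and $p\omega(y)$ is the set of limit points of this sequence. For the flow of a vector field $X$, the average over the times between $0$ and $\tau$ is $\Emp_\tau(X,y)$.

\begin{definition}[\cite{CE,CT}]
A measure $\mu$ is \emph{pseudo-physical} if $\Leb\{y:\dist(p\omega(y),\mu)<\e\}>0$ for every $\e>0$. It is \emph{physical} if $\Leb\{y:p\omega(y)=\{\mu\}\}>0$.
\end{definition}

\begin{definition}
A pair $(S,h)$ is \emph{admissible} if $S$ is a nonempty metrizable Choquet simplex and $h:S\to[0,\infty)$ is affine and upper semi-continuous. A map $f$ \emph{realizes} $(S,h)$ if there is an affine homeomorphism $\Lambda:S\to\M_f$ with $h_{\Lambda(s)}(f)=h(s)$ for all $s\in S$.
\end{definition}

\subsection{Statement of results}
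We construct a closed connected $6$-manifold $M$ and prove the following.

\noindent$\bullet$ Every admissible pair is realized by a minimal smooth diffeomorphism $f$ of $M$ (Theorem \ref{main}).

\noindent$\bullet$ One can require that $p\omega(y)$ contain all the ergodic measures of $f$, for Lebesgue almost every $y$. So all of them are pseudo-physical (Theorem \ref{main}).

\noindent$\bullet$ A pair is realized by a smooth diffeomorphism of a closed manifold if and only if it is admissible (Corollary \ref{char}).

\noindent$\bullet$ Every nonempty compact subset of $[0,\infty)$ is the set of entropies of the ergodic measures of a minimal smooth diffeomorphism (Corollary \ref{spectrum}).

\smallskip
The special case where $S$ is a point is the subject of a question of Herman \cite[p.~141]{K}. We do not treat dimensions $3$ to $5$, and we make no claim about volume preserving maps.

Besides \cite{CT}, the proof borrows several known ideas. The words of Section \ref{s3} are in the tradition of Grillenberger \cite{G} and of \cite{D,DS}. The mirror cancellation in Section \ref{s4} is that of Wilson's plug \cite{W}. Sections \ref{s6} and \ref{s7} use the conjugation method of Anosov and Katok \cite{AK}, in the Baire form of Fathi and Herman \cite{FH}. Running a hyperbolic flow in both directions is inspired by the non-uniform cocycles of Herman \cite{H} and Walters \cite{Wa}.

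\section{Two technical lemmas}

For a finite set $V$, let $\Delta(V)$ be the simplex of probability vectors on $V$, with the $\ell^1$ distance. We identify $V$ with its set of vertices. Affine maps between such simplices do not increase distances.

\begin{lemma}\label{approx}
Let $(S,h)$ be admissible. There are finite sets $V_n$ $(n\ge0)$ with $\#V_0=1$, affine maps $A_n:\Delta(V_{n+1})\to\Delta(V_n)$ with inverse limit $S$, and positive affine functions $h_n$ on $\Delta(V_n)$, such that
$$h_{n+1}<h_n\circ A_n,\qquad h_n(s_n)\to h(s)\ \text{ for all } s=(s_n)\in S.$$
The constant $h_0$ can be any sufficiently large number.
\end{lemma}

\begin{proof}
By \cite{LL}, $S$ is an inverse limit of finite-dimensional simplices under surjective affine maps. By \cite[\S I.1]{A} and metrizability, $h$ is the pointwise limit of continuous affine functions $g_1>g_2>\cdots$. The affine functions of a single coordinate of the inverse limit form a linear space which contains the constants and separates points. So they are uniformly dense among the continuous affine functions on $S$. Choose such a function $h_n$ with $g_{n+1}<h_n<g_n$. After telescoping the inverse system, $h_n$ depends on the $n$th coordinate. The inequalities pass to $\Delta(V_n)$ because the projections are onto. Finally, add a one-point simplex with a large constant $h_0$.
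\end{proof}

\begin{lemma}\label{limit}
Let $A_n,B_n:\Delta(V_{n+1})\to\Delta(V_n)$ be affine, with $\sum_n\sup_v\|A_nv-B_nv\|<\infty$. Then there is an affine homeomorphism $(s_n)\mapsto(y_n)$ between the two inverse limits such that $\|s_n-y_n\|\to0$.
\end{lemma}

\begin{proof}
Let $\e_m=\sup_v\|A_mv-B_mv\|$ and $y_n=\lim_mB_n\cdots B_{m-1}s_m$. Consecutive terms differ by at most $\e_m$. So the limit is uniform in $s$, and $\|y_n-s_n\|\le\sum_{m\ge n}\e_m$. Exchanging $A$ and $B$ gives a map in the other direction. The two maps are mutually inverse: for two points of either inverse limit, the distance between their $n$th coordinates is nondecreasing in $n$, so it tends to $0$ only if the points coincide.
\end{proof}

\section{Every admissible pair comes from a symmetric cascade}\label{s3}

Let $T$ be the shift on $\{\pm1,\pm2\}^\Z$. Define the \emph{reversal} $(\sigma a)_i=a_{-1-i}$ and the \emph{sign change} $(\kappa a)_i=-a_i$.

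\begin{theorem}\label{cascade}
Let $(S,h)$ be admissible. There are a number $t>0$, a subshift $K$, and an affine homeomorphism $s\mapsto\mu_s$ from $S$ onto the invariant measures of $K$, with the following properties.

\noindent{\rm(a)} $t\,h_{\mu_s}(T)=h(s)$.

\noindent{\rm(b)} The maps $\sigma$ and $\kappa$ preserve $K$ and every $\mu_s$.

\noindent{\rm(c)} Some $p\in K$ with $\sigma p=p$ lies in the support of every $\mu_s$. The constant sequence $1^\infty$ is not in $K$.

\noindent{\rm(d)} There is a subgroup $E\subset\R$ of measure zero, with $tE\cap\Z=\{0\}$, which contains $\omega$ whenever $e^{2\pi i\omega}$ is an eigenvalue of some $(T,\mu_s)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{approx} with $t=h_0/\log2$ irrational. Divide all the $h_n$ by $t$, so that $0<h_n\le h_0=\log 2$. Put $V_n^*=V_n\cup\{*\}$.

\noindent{\bf First step: the words.}
We construct lengths $\ell_n$ and disjoint sets $W_{n,i}$ $(i\in V_n^*)$ of words of length $\ell_n$, called words of \emph{level} $n$ and \emph{type} $i$. Each set is closed under reversal and sign change. The set $W_{n,*}=\{e_n,-e_n\}$ of \emph{markers} consists of two palindromes, and
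\begin{equation}\label{size}
h_n(i)\le \frac{\log\#W_{n,i}}{\ell_n}\le h_n(i)+2^{-n}\qquad(i\in V_n).
\end{equation}
At level $0$ we take $\ell_0=1$, the markers $\pm2$, and the words $\pm1$ for the remaining type.

Suppose that level $n$ is built. For $j\in V_{n+1}$ choose a rational vector $b(j)\in\Delta(V_n)$ within $2^{-n}$ of $A_n(j)$, with $h_n(b(j))>h_{n+1}(j)$. Let $b(*)\in\Delta(V_n)$ be any rational vector. Extend $A_n$ to $\Delta(V_{n+1}^*)$ by $A_n(*)=b(*)$; this does not change the inverse limit.

Take $k$ large, among the multiples of a fixed integer, so that all the numbers $m(j,i)=k\,b(j)_i/\#W_{n,i}$ are even integers. Set $\ell_{n+1}=(k+4)\ell_n$. Let $Q_j$ be the set of concatenations
$$u\,v\,w_1\cdots w_k\,v\,u,\qquad\{u,v\}=W_{n,*},$$
in which each word of $W_{n,i}$ $(i\in V_n)$ occurs exactly $m(j,i)$ times among $w_1,\dots,w_k$. By Stirling's formula and \eqref{size}, for $j\in V_{n+1}$,
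$$\liminf_{k\to\infty}\frac{\log\#Q_j}{\ell_{n+1}}\ge h_n(b(j))>h_{n+1}(j).$$
Three commuting involutions preserve $Q_j$: reversal, sign change, and \emph{block reversal}, which reverses the order of the $k+4$ blocks and leaves each block unchanged.

Since the $m(*,i)$ are even, $Q_*$ contains a palindrome $e_{n+1}$. For large $k$ we can choose disjoint sets $W_{n+1,j}\subset Q_j\setminus\{\pm e_{n+1}\}$, invariant under the three involutions, with
$$0\le\#W_{n+1,j}-\exp(\ell_{n+1}h_{n+1}(j))\le8.$$
Indeed, choose them in order of increasing $h_{n+1}(j)$; at each stage only an exponentially small part of $Q_j$ has been used. Then \eqref{size} holds at level $n+1$ for large $k$. We also require
\begin{equation}\label{kbig}
k\ge2^{n+3},\qquad\ell_{n+1}\ge n\log\#V_{n+1}^*,\qquad d(2\ell_{n+1}j_n/t,\Z)>1/4,
\end{equation}
where the sequence $(j_n)$ takes every nonzero integer value infinitely often. The last condition holds for infinitely many allowed $k$, because $t$ is irrational.

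Let $K_n$ be the subshift of all concatenations of words of level $n$, and let $K=\bigcap_nK_n$. A point of $K_n$ has a unique decomposition into such words. This follows by induction, since the boundaries of level $n+1$ are the middles of the runs of four markers of level $n$. By compactness, the decomposition depends continuously on the point.

\noindent{\bf Second step: the measures.}
Let $\mu$ be an invariant measure on $K$. Let $P_n$ be the law of the word of level $n$ which covers the coordinate $0$, and let $y_n\in\Delta(V_n^*)$ be the law of its type. Counting blocks gives
\begin{equation}\label{unif}
y_n=B_ny_{n+1},\qquad P_n(w)=y_{n,i}/\#W_{n,i}\quad(w\in W_{n,i}),
\end{equation}
where $B_n(j)=\frac{k}{k+4}b(j)+\frac4{k+4}\delta_*$. The laws $P_n$ determine $\mu$, because $\ell_n\to\infty$. So $\mu\mapsto(y_n)$ is a continuous affine injection into the inverse limit of the $B_n$. It is onto: given $(y_n)$, choose an invariant measure on $K_n$ with type law $y_n$, and take a limit point. Since $\|A_n(j)-B_n(j)\|\le2^{1-n}$, Lemma \ref{limit} gives the map $s\mapsto\mu_s$, with $\|y_n-s_n\|\to0$.

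The maps $\sigma$ and $\kappa$ do not change $(y_n)$, which proves (b). Let $p$ be a limit of points of $K$ which read $e_n$ on $[-\ell_n/2,\ell_n/2-1]$, as $n\to\infty$. Then $\sigma p=p$. Moreover $p$ is in the support of every $\mu_s$, because $P_n(e_n)>0$ for all $n$. Every word of level $1$ contains the letter $2$, so $1^\infty\notin K$. This proves (c).

\noindent{\bf Third step: the entropy.}
Write $H$ for the Shannon entropy, and let $\mu=\mu_s$. The system is a tower of height $\ell_n$ over a process with marginal $P_n$, so $h_\mu(T)\le H(P_n)/\ell_n$. Conversely, fix $L$ and cut the words of level $n$ into pieces of length $L$, in the $L$ possible ways. Subadditivity and concavity give
$$L\,H(P_n)\le\ell_nH(P_{n,L})+2L^2\log4,$$
where $P_{n,L}$ is the average law of the subwords of length $L$. As $n\to\infty$, $P_{n,L}$ tends to the law of $L$ consecutive letters under $\mu$. Letting $L\to\infty$ we get $H(P_n)/\ell_n\to h_\mu(T)$. On the other hand, \eqref{size}, \eqref{kbig} and \eqref{unif} give
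$$H(P_n)/\ell_n=h_n(s_n)+o(1)\to h(s)/t.$$
This proves (a).

\noindent{\bf Fourth step: the eigenvalues.}
Let $E=\{\omega:d(2\ell_n\omega,\Z)\to0\}$. By \eqref{kbig}, $tE\cap\Z=\{0\}$. So $E$ is a proper Borel subgroup of $\R$, and has measure zero.

Suppose that $\varphi\circ T=\lambda\varphi$, with $\varphi\ne0$ in $L^2(\mu_s)$. We may assume that $\varphi$ is bounded. Let $\varphi_n$ be its conditional expectation given the word $w$ of level $n$ covering $0$ and the position of $0$ in $w$. Then $\varphi_n\to\varphi$ in $L^2$, so
$$\langle\varphi_n\circ T^{\ell_n},\varphi_n\rangle=\lambda^{\ell_n}\|\varphi\|^2+o(1).$$
Let $w'$ be the word following $w$. The position of $0$ is independent of $(w,w')$. Outside an event of probability $o(1)$, both words lie in the same non-marker word of level $n+1$. By \eqref{unif} and invariance under block reversal, the law of $(w,w')$ on this event is symmetric. Exchanging $w$ and $w'$ conjugates the integrand on the left. Hence $\operatorname{Im}\lambda^{\ell_n}\to0$, and $\lambda^{2\ell_n}\to1$. This proves (d).
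\end{proof}

From now on we fix $(S,h)$ and the objects given by Theorem \ref{cascade}.

\section{Flows with no other invariant measures}\label{s4}

We first suspend $K$ in the sphere $\mathbb S^3\subset\mathbb C^2$. Put $\sigma(v,w)=(\bar v,\bar w)$ and $\kappa(v,w)=(-v,w)$. On $\{|v|<1\}$ use the coordinates $(x_1,x_2,\vartheta)$ defined by
$$v=\tfrac1{10}\big((x_1+x_2)+i(x_1-x_2)\big),\qquad w=\sqrt{1-|v|^2}\,e^{2\pi i\vartheta}.$$
In these coordinates $\sigma$ is $(x_2,x_1,-\vartheta)$ and $\kappa$ is $(-x_1,-x_2,\vartheta)$.

For a letter $a$, let $\phi_a(x)=a/4+x/100$ and $I_a=\phi_a([-1,1])$. Choose a $\kappa$-invariant planar vector field $Y$, supported in $(-2,2)^2$, whose time-one map $\Phi$ is $(x_1,\phi_a(x_2))$ on each $I_a\times[-1,1]$. Let $\beta$ be a bump function on $\T$, supported in $(0,1/2)$, with integral $1$. On $\{x_1^2+x_2^2\le16\}$ put
$$g=\partial_\vartheta+\beta(\vartheta)Y-\beta(-\vartheta)\sigma_*Y.$$
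Then $\sigma_*g=-g$ and $\kappa_*g=g$. Extend $g$ to $\mathbb S^3$, and average so that these identities still hold.

The return map to $\{\vartheta=0\}$ is $\sigma\Phi^{-1}\sigma\Phi$, which equals $(\phi_a^{-1}(x_1),\phi_a(x_2))$ on $I_a\times[-1,1]$. This is an affine horseshoe. We identify it with the full shift by
$$x_1=\lim_n\phi_{a_0}\cdots\phi_{a_n}(0),\qquad x_2=\lim_n\phi_{a_{-1}}\cdots\phi_{a_{-n}}(0),$$
and then $\sigma,\kappa$ agree with the maps of Section \ref{s3}.

Let $\hK$ be the union of the $g$-orbits of $K$. It is the suspension of $K$ with roof $1$. Its invariant measures are the suspensions $\nu_s$ of the $\mu_s$, and $\sigma,\kappa$ fix each of them. The Hausdorff dimension of $\hK$ is at most $1+2\log4/\log100<2$. An orbit which converges to $\hK$, in the future or in the past, lies in the stable or unstable set of the horseshoe. These sets have measure zero.

As $\sigma p=p$, we have $p=(v_0,w_0)$ with $v_0,w_0$ real and nonzero. Put
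$$u(v,w)=\frac{v_0\operatorname{Re}v}{1-w_0\operatorname{Re}w}.$$
Then $u\circ\sigma=u$ and $u\circ\kappa=-u$. The level sets of $u$ are cut out by a pencil of hyperplanes, exactly two of which are tangent to the sphere. The points of tangency are $p$ and $\kappa p$, where $u=1$ and $u=-1$. Thus \emph{$u$ has no critical point outside $\hK$.}

\begin{definition}
Let $\Sigma$ be the quotient of $\mathbb S^3\times\R$ by $D(\xi,z)=(\sigma\xi,z+1)$, and let $R$ be the involution of $\Sigma$ induced by $(\xi,z)\mapsto(\kappa\sigma\xi,-z)$. Choose a smooth $\psi\ge0$ on $\mathbb S^3$, invariant under $\sigma$ and $\kappa$, with zero set $\hK$. Put
$$X_0=\cos(\pi z)\,g+\big(\psi(\xi)+\sin^2(\pi z)\big)\partial_z .$$
\end{definition}

The field $X_0$ is $D$-invariant, so it is defined on $\Sigma$, and $R_*X_0=-X_0$. It equals $g$ on $\hK\times\{0\}$, which we identify with $\hK$. Note that $\Sigma$ and $R$ do not depend on $(S,h)$.

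\begin{lemma}\label{mirror}
For $\xi\notin\hK$, the orbit of $(\xi,0)$ in $\mathbb S^3\times\R$ passes through $(\xi,n)$ for every $n\in\Z$. These orbits project to closed orbits, which fill an open set $O\subset\Sigma$ of full measure. No point outside $O\cup\hK$ is recurrent.
\end{lemma}

\begin{proof}
For every integer $n$, the reflection $(\xi,z)\mapsto(\xi,2n+1-z)$ reverses $X_0$. If $\xi\notin\hK$, the orbit of $(\xi,n)$ leaves the level $n$ and reaches the level $n+1/2$. By symmetry it then reaches $(\xi,n+1)$. The same holds backwards. As $D^2(\xi,0)=(\xi,2)$, the projected orbit is closed. The set $O$ is open because $X_0$ is transverse to $(\mathbb S^3\setminus\hK)\times\{0\}$.

Any other orbit either lies in $\hK\times\Z$ or stays in a strip $n<z<n+1$. In the second case $z$ is strictly increasing, so the orbit is not recurrent. Moreover it converges to $\hK\times\{n+1\}$, while its first coordinate runs along a $g$-orbit. So that coordinate belongs to the stable or unstable set of the horseshoe, and such points form a null set.
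\end{proof}

We call $\xi$ the \emph{label} of the orbit through $(\xi,0)$. The label is a smooth submersion $\pi$ from the lift of $O$ onto $\mathbb S^3\setminus\hK$, with $\pi D=\sigma\pi$ and $\pi R=\kappa\sigma\pi$. On $O$ it is defined up to $\sigma$. So $U=u\circ\pi$ is a well defined first integral on $O$.

A vector field $V$ on $\mathbb S^3\setminus\{p,\kappa p\}$ is \emph{ascending} if $du(V)=1$, $\sigma_*V=V$ and $\kappa_*V=-V$. Fix an $R$-invariant metric on $\Sigma$. Let $\widetilde V$ be the lift of $V$ by $\pi$ which is orthogonal to $X_0$. It is a vector field on $O$, and $R_*\widetilde V=-\widetilde V$. A \emph{weight} is a smooth $R$-invariant function $\chi\ge0$ on $O$ such that $\chi\widetilde V$, extended by zero, is smooth on $\Sigma$.

Every $R$-invariant open subset of $O$ is the set $\{\chi>0\}$ for some weight. To see this, take $\chi=\sum c_i\chi_i$, where the $\chi_i$ are invariant bump functions exhausting the set and the $c_i>0$ decrease fast enough. We put
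$$X_\chi=X_0+\chi\widetilde V .$$

\begin{proposition}\label{nomore}
For every weight $\chi$ we have $R_*X_\chi=-X_\chi$. If $\chi>0$ on $O$, the invariant measures of $X_\chi$ are exactly the $\nu_s$.
\end{proposition}

\begin{proof}
The first claim is clear. The closed set $\Sigma\setminus O$ is invariant under $X_0$, and $X_\chi=X_0$ on it. So $O$ is invariant under $X_\chi$. On $O$ we have $X_\chi U=\chi>0$, so no point of $O$ is recurrent. By Lemma \ref{mirror} and Poincar\'e recurrence, every invariant measure is supported on $\hK$.
\end{proof}

\section{All ergodic measures of the flow are pseudo-physical}\label{s5}

We now choose $V$ and $\chi$, following the scheme of \cite{CT}. We approximate ergodic measures by closed orbits, and then shrink most of the volume onto those orbits. Let $\omega_\xi$ be the invariant probability on the closed $X_0$-orbit with label $\xi$. It depends continuously on $\xi\notin\hK$, and $\omega_{\sigma\xi}=\omega_\xi$.

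\begin{lemma}\label{closed}
Let $s$ be an extreme point of $S$ and let $\e>0$. There are labels $\xi$ arbitrarily close to $p$ with $\dist(\omega_\xi,\nu_s)<\e$.
\end{lemma}

\begin{proof}
Since $p$ is in the support of the ergodic measure $\mu_s$, there is $a\in K$ close to $p$ which is generic for $\mu_s$ in both time directions. Let $\xi_m$ be the point of the horseshoe which agrees with $a$ on $[-m,m]$ and reads $1$ elsewhere. Then $\xi_m\notin\hK$ and $\xi_m\to a$.

Follow the $X_0$-orbit of $(\xi_m,0)$ until $z=1/2$. Its first coordinate is $g^{\zeta(\tau)}\xi_m$, where $\zeta'=\cos\pi z$. Let $\zeta_m$ be the final value of $\zeta$. Then $\zeta_m\to\infty$, since the orbit of $(a,0)$ stays in $\{z=0\}$. Also $\zeta_m\le m+C$ with $C$ independent of $m$. Indeed $1^\infty\notin K$, so $\psi(g^\zeta\xi_m)$ is bounded away from $0$ once $\zeta-m$ exceeds a constant.

Fix $\eta>0$. The time spent in $\{z\ge\eta\}$ is bounded independently of $m$. So is the measure of the set of $\zeta\in[0,m+C]$ for which $g^\zeta\xi_m$ and $g^\zeta a$ are more than $\eta$ apart. Hence the time averages along this arc converge to $\nu_s$ as $m\to\infty$. The same holds for the backward arc down to $z=-1/2$. The rest of the closed orbit is the image of these two arcs under $(\xi,z)\mapsto(\sigma\xi,-z)$, which fixes $\n u_s$. Thus $\omega_{\xi_m}\to\nu_s$.
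\end{proof}

\begin{proposition}\label{osc}
There are an ascending field $V$ and a weight $\chi>0$ with the following property. For almost every $x\in\Sigma$, every ergodic $\nu_s$ is a limit point of $\Emp_\tau(X_\chi,x)$, both as $\tau\to+\infty$ and as $\tau\to-\infty$.
\end{proposition}

\begin{proof}
Let $(s_j)$ be a sequence which runs infinitely often through each point of a countable dense set of extreme points. By Lemma \ref{closed} there are compact $\sigma$-invariant sets $C_j\subset\{u>0\}\setminus\hK$ with nonempty interior such that
$$\dist(\omega_\xi,\nu_{s_j})<1/j\ \ (\xi\in C_j),\qquad \max_{C_j}u<\min_{C_{j+1}}u,\qquad \min_{C_j}u\to1 .$$

\noindent{\bf First step: shrinking.}
The ascending field $\nabla u/|\nabla u|^2$ of the round metric identifies $\mathbb S^3\setminus\{p,\kappa p\}$ with $L\times(-1,1)$. Here $L=\{u=0\}$ is a $2$-sphere, on which $\sigma$ acts as a half-turn. The integral curves of any ascending field are parametrized by $L$. We modify the field between the levels of $C_{j-1}$ and $C_j$, for $j=1,2,\dots$ in turn, so that the curves which miss $C_j$ have area less than $1/j$ in $L$.

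To do this, remove the two fixed points from $L$ and divide by $\sigma$, obtaining a connected surface. All but a small proportion of the arriving curves pass through finitely many disjoint closed discs in this surface. A compactly supported isotopy moves these discs into any given nonempty open set, in particular into the projection of the interior of $C_j$. Lift this isotopy and realize it by adding a field tangent to the levels of $u$. On $\{u<0\}$ define $V$ by symmetry under $\kappa$.

Since $\hK$ has Hausdorff dimension less than $2$, almost every $V$-curve avoids $\hK$. Let $\Omega_j$ be the set of $x\in O$ such that $|U(x)|<\min_{C_j}u$, and such that the $V$-curve through the label of $x$ avoids $\hK$ and meets $C_j$. Then $\Leb(\Omega_j)\to1$.

\noindent{\bf Second step: stopping and restarting.}
Let $Z_j\subset O$ be the compact set of points with label in $C_j\cup\kappa C_j$. Let $\chi_0$ be a weight with zero set $\bigcup_jZ_j$. Let $\beta_j$ be a compactly supported weight which is positive on $Z_j$ and vanishes on the other $Z_i$. We choose $\e_j>0$ inductively, and put $\chi_j=\chi_{j-1}+\e_j\beta_j$.

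The zero set of $\chi_{j-1}$ is $\bigcup_{i\ge j}Z_i$. Under $X_{\chi_{j-1}}$, the label of a point $x\in\Omega_j$ moves up its $V$-curve with speed $\chi_{j-1}$. So it converges to the first point $\xi$ of $C_j$ on this curve, and the time averages of $x$ converge to $\omega_\xi$. Therefore $X=X_{\chi_{j-1}}$ satisfies
\begin{equation}\label{open}
\Leb\{x:\exists\,\tau\ge j,\ \dist(\Emp_\tau(X,x),\nu_{s_j})<1/j\}>\Leb(\Omega_j)-1/j .
\end{equation}
This is a $C^1$-open condition on $X$. If the $\e_j$ decrease fast enough, then $\chi=\lim\chi_j$ is a positive weight and $X_\chi$ satisfies \eqref{open} for all $j$.

Along any sequence of indices $j$, almost every $x$ belongs to infinitely many of the sets in \eqref{open}, because their measures tend to $1$. The set of limit points is closed, so the claim for $\tau\to+\infty$ follows. Applying $R$ gives the claim for $\tau\to-\infty$.
\end{proof}

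Let $G^\tau$ be the flow of $tX_\chi$, with $\chi$ as in Proposition \ref{osc}. Its invariant measures are the $\nu_s$, and
\begin{equation}\label{G}
RG^\tau R=G^{-\tau},\qquad R_*\nu_s=\nu_s,\qquad h_{\nu_s}(G^1)=h(s),\qquad p\in\operatorname{supp}\nu_s .
\end{equation}
By Theorem \ref{cascade}(d), the eigenfrequencies of all the flows $(G,\nu_s)$ lie in $tE$.

\section{Typical limits have no extra invariant measures}\label{s6}

Call $(\alpha,\rho)$ \emph{nonresonant} if $\rho\ne0$ and $(j+l\alpha)/\rho\notin tE$ for all $(j,l)\in\Z^2\setminus\{0\}$. For irrational $\alpha$ this holds for almost every $\rho$. Since $tE\cap\Z=\{0\}$, the set $\mathcal A$ of Diophantine $\alpha$ with $(\alpha,1)$ nonresonant has full measure.

\begin{lemma}\label{product}
If $(\alpha,\rho)$ is nonresonant, the invariant measures of the map $(\theta,x)\mapsto(\theta+\alpha,G^\rho x)$ of $\T\times\Sigma$ are the measures $\Leb\otimes\nu_s$.
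\end{lemma}

\begin{proof}
Let $m$ be invariant. The compact group $Q=(\T\times\R)/\Z(\alpha,\rho)$ acts on the translates of $m$. Their average $\bar m$ is invariant under $\T\times\R$, so $\bar m=\Leb\otimes\nu_s$ for some $s$. A character of $Q$ has the form $\gamma=e^{2\pi i(l\theta+\omega\tau)}$, with $l\alpha+\omega\rho\in\Z$. The measure $\int_Q\gamma(q)\,q_*m\,dq$ has a bounded density with respect to $\bar m$, and this density is an eigenfunction of the action. If it is nonzero, then $\omega\in tE$, and nonresonance forces $\gamma=1$. So the continuous map $q\mapsto q_*m$ has no nontrivial Fourier coefficient, and $m=\bar m$.
\end{proof}

\begin{definition}
Let $M$ be the quotient of $\T\times\R\times\Sigma$ by $(\theta,c,x)\mapsto(\theta,c+1,Rx)$. It is a closed connected $6$-manifold, independent of $(S,h)$. A \emph{speed} is a smooth function $r:\R\to\R$ with $r(c+1)=-r(c)$. By \eqref{G}, the formula
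$$F_{\alpha,r}(\theta,c,x)=(\theta+\alpha,\,c,\,G^{r(c)}x)$$
defines a diffeomorphism of $M$. Put $\Lambda_0(s)=\Leb\otimes\delta_0\otimes\nu_s$. A \emph{model} is a pair $(F_{\alpha,r},\Lambda_0)$ with $\alpha\in\mathcal A$ and $r(0)=1$.
\end{definition}

The group $\Diff^\infty(M)$ acts by homeomorphisms on the completely metrizable space $\Diff^\infty(M)\times C(S,\mathcal P(M))$, by
$$H\cdot(f,\Lambda)=(HfH^{-1},H_*\circ\Lambda).$$
Let $\mathcal C$ be the set of conjugates of models, and let $\X$ be its closure. A property is \emph{typical} if it holds on a dense $G_\delta$ subset of $\X$. For every $(f,\Lambda)\in\X$, the map $\Lambda$ is affine and takes values in $\M_f$.

All our perturbations come from the next lemma. A \emph{loop} is a smooth family $(k_\theta)_{\theta\in\T}$ of increasing diffeomorphisms of $\R$ which commute with $c\mapsto c+1$.

\begin{lemma}\label{loop}
Let $\alpha\in\R$, let $r$ be a speed and let $(k_\theta)$ be a loop. Define the speed $\bar r(c)=\int_\T r(k_\theta c)\,d\theta$. There are $\alpha_n\in\mathcal A$, integers $q_n\to\infty$, and diffeomorphisms of $M$ of the form
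$$H_n(\theta,c,x)=(\theta,\ k_{q_n\theta}c,\ G^{\Gamma_n(\theta,c)}x)$$
such that $H_nF_{\alpha_n,\bar r}H_n^{-1}\to F_{\alpha,r}$. Moreover
\begin{equation}\label{push}
(H_n)_*(\Leb\otimes\delta_c\otimes\nu_s)=\int_\T\delta_\theta\otimes\delta_{k_{q_n\theta}c}\otimes\nu_s\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
Take fractions $m_n/q_n\to\alpha$ with $q_n\to\infty$. For $\alpha_n\in\mathcal A$, the equation
$$\Gamma_n(\theta+\alpha_n,c)-\Gamma_n(\theta,c)=r(k_{q_n\theta}c)-\bar r(c)$$
has a unique smooth solution with mean zero in $\theta$. By uniqueness $\Gamma_n(\theta,c+1)=-\Gamma_n(\theta,c)$, so $H_n$ is defined on $M$. A direct computation gives
$$H_nF_{\alpha_n,\bar r}H_n^{-1}(\theta,c,x)=\big(\theta+\alpha_n,\ k_{q_n\theta+q_n\alpha_n}k_{q_n\theta}^{-1}c,\ G^{r(c)}x\big).$$
For fixed $n$, the right side tends to $F_{m_n/q_n,r}$ as $\alpha_n\to m_n/q_n$. So it suffices to take $\alpha_n$ close enough to $m_n/q_n$. Formula \eqref{push} holds because $\nu_s$ is $G$-invariant.
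\end{proof}

\begin{theorem}\label{typ1}
For a typical $(f,\Lambda)\in\X$ we have $\M_f=\Lambda(S)$, and for almost every $y\in M$ the set $p\omega(y)$ contains $\Lambda(s)$ for all extreme points $s$.
\end{theorem}

\begin{proof}
For $\e>0$, $N\ge1$ and an extreme point $s$, consider the conditions
\begin{gather}
\dist(m,\Lambda(S))<\e\quad\text{for all }m\in\M_f,\label{U}\\
\Leb\{y:\exists\,n\ge N,\ \dist(\Emp_n(f,y),\Lambda(s))<\e\}>1-\e .\label{O}
\end{gather}
Both are open in $\X$. For \eqref{U}, this is because a limit of invariant measures of converging maps is invariant under the limit map. It suffices to prove that both are dense, and then to intersect over $\e=1/N$ and a countable dense set of extreme points.

Let $(F,\Lambda_0)$ be a model, with $F=F_{\alpha,r}$. We will find $(f_n,\Lambda_0)\in\mathcal C$ and $\delta_n\to0$ such that $f_n\to F$ and:

\noindent(i) every $m\in\M_{f_n}$ is within $\delta_n$ of $\Lambda_0(S)$;

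\noindent(ii) for almost every $y$ and every extreme $s$, the sequence $(\Emp_N(f_n,y))_N$ has a limit point within $\delta_n$ of $\Lambda_0(s)$.

\noindent This is enough for density. Indeed, a fixed conjugacy preserves null sets and acts uniformly continuously on $\mathcal P(M)$.

Let $\eta=1/n$, with $n\ge3$. Take a smooth $1$-periodic function $w>0$ with $\int_0^1w=1$ and $\int_{-\eta}^{\eta}w\ge1-\eta$. Consider the loop
$$k_\theta c=\int_0^cw(c'-\theta)\,dc' .$$
It fixes $0$. It also shrinks the complement of the arc $[\theta-\eta,\theta+\eta]$ of $\R/\Z$ to length at most $\eta$. If this arc contains neither $0$ nor $c$, then $k_\theta c$ is within $\eta$ of $\Z$. Thus
\begin{equation}\label{shrink}
\Leb\{\theta:d(k_\theta c,\Z)>\eta\}\le4\eta\qquad\text{for \emph{every} }c .
\end{equation}
Lemma \ref{loop} gives $H$ and $\alpha'\in\mathcal A$ with $HF_{\alpha',\bar r}H^{-1}$ within $1/n$ of $F$. By Fubini's theorem there are arbitrarily small $\lambda$ such that, for $r_n(c)=\bar r(c)+\lambda\sin\pi c$, the pair $(\alpha',r_n(c))$ is nonresonant for almost every $c$. Choose such a $\lambda$ with $f_n=HF_{\alpha',r_n}H^{-1}$ still within $1/n$ of $F$. Since $k_\theta0=0$, we have $r_n(0)=1$ and $H_*\circ\Lambda_0=\Lambda_0$. So $(f_n,\Lambda_0)\in\mathcal C$.

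To prove (i), note that $\alpha'$ is irrational. So each invariant measure of $F_{\alpha',r_n}$ projects to a product measure in the variables $(\theta,c\bmod1)$, with Lebesgue measure as first factor. By \eqref{shrink}, every $m_n\in\M_{f_n}$ gives mass at least $1-4/n$ to $\{d(c,\Z)\le1/n\}$. Any limit point of such measures is therefore $F$-invariant and supported on $\{c=0\}$. By Lemma \ref{product} it belongs to $\Lambda_0(S)$. This gives (i).

To prove (ii), take $(\theta,c,x)$ such that $x$ satisfies Proposition \ref{osc} and $(\alpha',\rho)$ is nonresonant, where $\rho=r_n(c)$. Almost every point is of this kind. Given an extreme $s$, choose $N_i\to\infty$ such that the $G$-averages of $x$ between the times $0$ and $N_i\rho$ tend to $\nu_s$. By Lemma \ref{product}, any limit point of the averages of $(\theta,c,x)$ under $F_{\alpha',r_n}$ at the times $N_i$ has the form $\Leb\otimes\delta_c\otimes\nu_{s'}$. Averaging its last factor under $G^\tau$, for $\tau$ between $0$ and $\rho$, shows that $s'=s$.

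Finally, since $R_*\nu_s=\nu_s$, the measure $\delta_\theta\otimes\delta_j\otimes\nu_s$ on $M$ is the same for all integers $j$. By \eqref{push} and \eqref{shrink}, the measure $H_*(\Leb\otimes\delta_c\otimes\nu_s)$ is therefore close to $\Lambda_0(s)$ for large $n$, uniformly in $c$ and $s$. This gives (ii).
\end{proof}

\section{Typical limits are minimal}\label{s7}

The measures $\Lambda_0(s)$ have small support. We can spread them out wherever the speed vanishes on an interval, because there the fibre $\Sigma$ may be moved freely. The next lemma creates such an interval.

\begin{lemma}\label{pause}
Let $r$ be a speed with $r(0)=1$ and $r'(0)\ne0$, and let $c_1\in(0,1)$. There is a loop such that $k_\theta0=0$ for all $\theta$, $k_\theta(1/2)=c_1$ for some $\theta$, and $\bar r$ vanishes near $1/2$.
\end{lemma}

\begin{proof}
We have $r(1)=-r(0)$ and $r'(1)=-r'(0)$. So both $r$ and $r'$ take both signs on $(0,1)$. Choose a smooth $a:\T\to(0,1)$ which takes the value $c_1$, such that $r'\circ a$ takes both signs and $\int r(a(\theta))\,d\theta=0$. For this, let $a$ visit the required points during a short arc, and adjust it on the rest of the circle by the intermediate value theorem.

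There is a smooth $b:\T\to(0,\infty)$ with $\int r'(a)\,b\,d\theta=0$. Consider the equation
$$\int_\T r\big(a+c\,b+e\,r'(a)\big)\,d\theta=0 .$$
It holds at $(c,e)=(0,0)$. There the $c$-derivative of the left side is $0$, and the $e$-derivative is $\int r'(a)^2\,d\theta>0$. So it has a smooth solution $e(c)$ near $0$, with $e(0)=e'(0)=0$. For small $|c|$ put
$$k_\theta(1/2+c)=a(\theta)+c\,b(\theta)+e(c)\,r'(a(\theta)).$$
These are increasing embeddings of a neighborhood of $1/2$ into $(0,1)$. After shrinking the neighborhood, they extend to a loop fixing $0$. Indeed, this is possible locally in $\theta$, and the conditions are convex, so the local extensions can be glued by a partition of unity.
\end{proof}

\begin{theorem}\label{typ2}
For a typical $(f,\Lambda)\in\X$, every $\Lambda(s)$ has full support.
\end{theorem}

\begin{proof}
For a nonempty open set $B\subset M$, let $\mathcal V_B$ be the set of $(f,\Lambda)\in\X$ with $\Lambda(s)(B)>0$ for all $s$. It is open, since $S$ is compact. Also $H\cdot\mathcal V_{H^{-1}B}=\mathcal V_B$. So it suffices to show that every model $(F_{\alpha,r},\Lambda_0)$ lies in the closure of every $\mathcal V_B$.

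\noindent{\bf First case:} $B$ contains a point $(\theta_1,1/2,p)$.
Take a smooth $a:\T\to[0,1/2]$ which attains $1/2$ and vanishes outside an arc of small length $\eta$. Let $k_\theta c=c+a(\theta)$ and $\lambda=\int r(a(\theta))\,d\theta$, so that $\lambda\to1$ as $\eta\to0$. Apply Lemma \ref{loop} to the speed $r/\lambda$, whose averaged speed is $1$ at $0$. We obtain $(f_n,\Lambda_n)\in\mathcal C$ with $f_n\to F_{\alpha,r/\lambda}$ and
$$\Lambda_n(s)=\int_\T\delta_\theta\otimes\delta_{a(q_n\theta)}\otimes\nu_s\,d\theta .$$
This measure is within $\eta$ of $\Lambda_0(s)$. Its support contains $(\theta,a(q_n\theta),p)$ for every $\theta$. For large $n$ there is $\theta$ near $\theta_1$ with $a(q_n\theta)=1/2$, so $(f_n,\Lambda_n)\in\mathcal V_B$. Now let $\eta\to0$.

\noindent{\bf Second case:} $r$ vanishes near $1/2$, and $B$ contains a point $(\theta_1,1/2,x_1)$.
Since $\Sigma$ is connected, there is a smooth family $(\varphi_c)_{0\le c\le1}$ of diffeomorphisms of $\Sigma$ with $\varphi_{1/2}(p)=x_1$, equal to the identity outside a small neighborhood of $1/2$ on which $r=0$. The map $H(\theta,c,x)=(\theta,c,\varphi_cx)$ fixes the model. The set $H^{-1}B$ falls under the first case, and the claim follows.

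\noindent{\bf General case.}
Adding a small multiple of $\sin\pi c$ to $r$, we may assume that $r'(0)\ne0$. The set $B$ contains a point $(\theta_1,c_1,x_1)$ with $0<c_1<1$. Apply Lemma \ref{loop} to the loop of Lemma \ref{pause}. Since the loop fixes $0$, the pairs $(F_{\alpha_n,\bar r},\Lambda_0)$ are models, and
$$H_n\cdot(F_{\alpha_n,\bar r},\Lambda_0)\to(F_{\alpha,r},\Lambda_0).$$
For large $n$ there is $\theta$ near $\theta_1$ with $k_{q_n\theta}(1/2)=c_1$, so $H_n^{-1}B$ meets $\{c=1/2\}$. By the second case, $(F_{\alpha_n,\bar r},\Lambda_0)$ is in the closure of $\mathcal V_{H_n^{-1}B}$. Applying $H_n$ and passing to the limit finishes the proof.
\end{proof}

\section{The entropy function}

We use the following consequence of Yomdin's estimates \cite{Y}.

\begin{theorem}[Newhouse \cite{N}]\label{usc}
If $f_n\to f$ in $\Diff^\infty$ of a closed manifold, $m_n\in\M_{f_n}$ and $m_n\to m$, then $\limsup h_{m_n}(f_n)\le h_m(f)$.
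\end{theorem}

\begin{theorem}\label{main}
Every admissible pair $(S,h)$ is realized by a minimal smooth diffeomorphism $f$ of $M$ such that, for almost every $y\in M$, the set $p\omega(y)$ contains all the ergodic measures of $f$. In particular, every ergodic measure is pseudo-physical, and there is no physical measure unless $S$ is a point.
\end{theorem}

\begin{proof}
For $(f,\Lambda)\in\mathcal C$ the map $\Lambda$ is injective, and $h_{\Lambda(s)}(f)=h(s)$ by \eqref{G}. By Theorem \ref{usc}, the inequality $h_{\Lambda(s)}(f)\ge h(s)$ therefore holds on all of $\X$.

Fix a metric $d$ on $S$, and continuous functions $g_n>h$ which converge pointwise to $h$. Consider the conditions
$$h_{\Lambda(s)}(f)<g_n(s)\ \text{ for all }s,\qquad\quad\Lambda(s)\ne\Lambda(s')\ \text{ whenever }d(s,s')\ge1/n .$$
They are open in $\X$, by Theorem \ref{usc} and the compactness of $S$. They hold on the dense set $\mathcal C$. So for a typical pair, $\Lambda$ is injective and $h_{\Lambda(s)}(f)=h(s)$ for all $s$.

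By Baire's theorem, some pair $(f,\Lambda)$ has these properties and also satisfies Theorems \ref{typ1} and \ref{typ2}. Then $\Lambda$ is an affine homeomorphism onto $\M_f$, so $f$ realizes $(S,h)$. The ergodic measures are the images of the extreme points, and Theorem \ref{typ1} gives the statement on $p\omega(y)$. Every nonempty closed invariant set carries an invariant measure, and all invariant measures have full support. Hence $f$ is minimal.
\end{proof}

\begin{corollary}\label{char}
Let $S$ be a compact convex set and let $h$ be a function on $S$. The following are equivalent:

\noindent{\rm(i)} $(S,h)$ is admissible;

\noindent{\rm(ii)} $(S,h)$ is realized by a smooth diffeomorphism of a closed manifold;

\noindent{\rm(iii)} $(S,h)$ is realized by a minimal smooth diffeomorphism of $M$.
\end{corollary}

\begin{proof}
Theorem \ref{main} shows that (i) implies (iii), which implies (ii). The entropy function of a diffeomorphism of a closed manifold is finite and affine, so (ii) implies (i) by Theorem \ref{usc}.
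\end{proof}

\begin{corollary}\label{spectrum}
Every nonempty compact set $C\subset[0,\infty)$ is the set of entropies of the ergodic measures of a minimal smooth diffeomorphism of $M$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $S=\mathcal P(C)$ and $h(s)=\int x\,ds(x)$.
\end{proof}

\end{document}
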